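\documentclass[11pt]{amsart}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\PP}{\mathbb{P}^1\times\mathbb{P}^1}

\title{Non-commutative Zariski problem for skew fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Over any field we construct infinitely many pairwise non-isomorphic finitely generated skew fields which become isomorphic when one free variable is adjoined.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $k$. Let $K$ be the free skew field on two variables $x,y$ over $k$, and let $F=K(c)$ be obtained from it by adjoining a central variable. For an integer $n\ge0$, adjoin to $F$ two more variables $u,v$, which commute with $k$ and satisfy one linear relation:
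\begin{equation}\label{relation}
xu-ux=vc^n-yv.
\end{equation}
The resulting ring $T_n$ has a universal skew field of fractions, which we denote by $D_n$.

We write $E\circ E'$ for Cohn's coproduct of skew fields, the universal skew field of fractions of their free product over $k$. The passage from $E$ to $E\circ k(t)$ is the non-commutative analog of multiplying a variety by a line. For $n=0$ the relation \eqref{relation} can be solved for $v$, so $D_0=F\circ k(u)$. If we adjoin a free variable $t$, it can be solved for every $n$. Indeed, the elements
\begin{equation}\label{substitution}
z_1=u+yt-tc^n,\qquad z_2=v+tx-xt
\end{equation}
satisfy
\begin{equation}\label{inverse}
xz_1-z_1x+yz_2-z_2c^n=(xy-yx)\,t,
\end{equation}
so $t,u,v$ can be recovered from $z_1,z_2$.

Our result is that the extra variable cannot be dispensed with, and that it erases the number $n$.

\begin{theorem}\label{main_thm}
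Let $k$ be any field.
\begin{enumerate}
\item For every $n\ge0$ we have $D_n\circ k(t)\cong F\circ k(z_1)\circ k(z_2)$.
\item The skew fields $D_0,D_1,D_2,\dots$ are pairwise non-isomorphic over $k$.
\item For $n\ge1$ there is no skew field $E$ with $D_n\cong E\circ k(t)$.
\end{enumerate}
\end{theorem}

Zariski asked whether an isomorphism $L(t)\cong L'(t)$ of commutative function fields implies $L\cong L'$. This was disproved in \cite{BCSS}. We call the same question for $E\circ k(t)$ \textit{the non-commutative Zariski problem}, and the theorem answers it in the negative. Part (3) also shows that the uniqueness of free decompositions, known for groups by the theorems of Kurosh and Grushko, fails for skew fields: $D_1$ has no free variable to split off, while $D_1\circ k(t)$ has two.

One case remains open. We do not know whether $E$ must be a free skew field over $k$ when $E\circ k(t)$ is. Our examples contain the commutative field $k(x,c)$, and the proof depends on it.

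Birational geometry in freely non-commuting variables was proposed by Kontsevich \cite{Kon}. Usnich lifted the plane Cremona group to such variables \cite{Us07} and proved the non-commutative Laurent phenomenon \cite{Us10}; see also \cite{BR,LS}. The L\"uroth problem of this geometry, which goes back to Cohn and Schofield \cite{Sch}, was recently answered in the negative by Derksen and Vol\v{c}i\v{c} \cite{DV}. Cancellation for free products of algebras is studied in \cite{DY,BERRYZ}. We know of no earlier counterexample for skew fields.

Our construction follows Hochster \cite{Ho}, who took the symmetric algebra of a stably free module. In commutative geometry this gives nothing birationally, because a module over a field is free. But $T_n$ is the tensor ring of a \textit{bimodule} over $F$, and a stably free bimodule need not be free. The one we use is a form of the example of Ojanguren and Sridharan \cite{OS}. The difficulty is to show that it is still visible after all non-zero elements are inverted.

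The proof has three steps. First we take a skew field $\Delta$, two non-commuting elements $g,h\in\Delta$, and two rational functions $\sigma,\tau$ on $\PP$. After a sequence of blow-ups the functions become morphisms to $\mathbb{P}^1$, and the row $(g-\sigma,h-\tau)$ defines a surjection
\[
\Delta\otimes\big(\sigma^*O(-1)\oplus\tau^*O(-1)\big)\longrightarrow\Delta\otimes O.
\]
Up to a twist, these are the pull-backs of the three line bundles $O(0,1)$, $O(1,0)$, $O(1,1)$ from which the non-commutative variables are built in \cite{Us10}. The kernel has rank one, and its second Chern number is the degree of the map $(\sigma,\tau)$. In Lemma \ref{chern} we prove that this number depends only on the generic fibre of the kernel. For modules over quaternion polynomial rings, Chern classes were used in a related way in \cite{KPS}.

Next we attach to a skew field $D$ the module $H^1(D,D\otimes D^{\op})$ of derivations modulo inner derivations. It is the analog of the module $H^1(G,kG)$ which counts the ends of a group. Derivations were already used in \cite{Sch} to tell free skew fields apart. In Lemma \ref{ends} we find that for $D_n$ this module is the kernel of the row
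\[
(x\otimes1-1\otimes x,\;\; y\otimes1-1\otimes c^n).
\]

Finally we construct a valuation on $D_n\circ k(t)$ whose residue field is the commutative field $k(x,c)$, and we apply it to the second tensor factor. Since our modules have rank one, an isomorphism between them survives this reduction (Lemma \ref{reduction}). This brings us to the situation of the first step, and $n$ is recovered as a Chern number.

\section{Chern number of a non-commuting pair}

All rings are $k$-algebras, all maps are $k$-linear, and $\otimes$ is taken over $k$. Matrices act on columns, so their kernels and images are right modules.

In this section $\Delta$ is any skew field with the following property:
\begin{equation}\label{regular}
\Delta\otimes L\ \text{ is a domain for every commutative field } L\supset k.
\end{equation}
If $L$ is finitely generated, then $\Delta\otimes L$ is noetherian. It therefore has a skew field of fractions, and we can speak of the rank of a module.

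Take $g,h\in\Delta$ with $gh\ne hg$. Let $C$ be a commutative ring with elements $\sigma_0,\sigma_1,\tau_0,\tau_1$ such that $\sigma_0C+\sigma_1C=\tau_0C+\tau_1C=C$. Over $\Delta\otimes C$ we have the row
\begin{equation}\label{row}
\rho=(\alpha,\beta)=(g\otimes\sigma_0-1\otimes\sigma_1,\;\; h\otimes\tau_0-1\otimes\tau_1).
\end{equation}

\begin{lemma}\label{unimodular}
There is a column $\rho'$ over $\Delta\otimes C$ with $\rho\rho'=1$.
\end{lemma}
\begin{proof}
Let $I$ be the right ideal generated by $\alpha$ and $\beta$. The elements of $C$ are central. Since $\alpha\beta-\beta\alpha=(gh-hg)\otimes\sigma_0\tau_0$, we have $\sigma_0\tau_0\in I$. Then $\sigma_1\tau_0=\sigma_0\tau_0g-\alpha\tau_0\in I$, and so $\tau_0\in I$. Then $\tau_1=\tau_0h-\beta\in I$, and so $1\in I$.
\end{proof}

Hence the kernel of $\rho$ is the image of the idempotent $2\times2$ matrix $1-\rho'\rho$. This remains true after any change of rings.

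Now let $C=L=k(\xi,\eta)$ be the function field of $\PP$, and let $\sigma=\sigma_1/\sigma_0$ and $\tau=\tau_1/\tau_0$ be points of $L\cup\{\infty\}$. We denote the kernel of $\rho$ by
\[
M(g,h;\sigma,\tau).
\]
It is a projective $\Delta\otimes L$-module of rank one. For $\sigma=\tau=\infty$ it is free. We write $\deg(\sigma,\tau)$ for the degree of the rational map $(\sigma,\tau):\PP\dashrightarrow\PP$, with the convention that the degree is $0$ if the map is not dominant.

The following remark is used twice, and it is the reason why rank one matters.

\begin{lemma}\label{rank_one}
Let $e,e'$ be idempotent matrices over a noetherian domain, whose images have rank one. If $U=e'Ue$ and $V=eVe'$ are non-zero, then $VU\ne0$.
\end{lemma}
\begin{proof}
Over the skew field of fractions, $U$ and $V$ are non-zero maps between one-dimensional spaces.
\end{proof}

\begin{lemma}\label{chern}
If $M(g,h;\sigma,\tau)\cong M(g',h';\sigma',\tau')$, then $\deg(\sigma,\tau)=\deg(\sigma',\tau')$.
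\end{lemma}
\begin{proof}
By successive blow-ups of closed points of $\PP$ we obtain a regular projective surface $X$ on which $\sigma,\tau,\sigma',\tau'$ are morphisms to $\mathbb{P}^1$. Let $A,B,A',B'$ be divisors of the pull-backs of $O(1)$ under these four morphisms. Then
\[
A\cdot B=\deg(\sigma,\tau),\qquad A'\cdot B'=\deg(\sigma',\tau').
\]

For a divisor $G$ put $O_\Delta(G)=\Delta\otimes O_X(G)$. In \eqref{row} take for $\sigma_i$ and $\tau_i$ the pull-backs of the homogeneous coordinates of $\mathbb{P}^1$. By Lemma \ref{unimodular} we get a locally split exact sequence of right $O_\Delta$-modules:
\begin{equation}\label{sequence}
0\rightarrow\mathcal{M}\rightarrow O_\Delta(-A)\oplus O_\Delta(-B)\xrightarrow{\ \rho\ }O_\Delta\rightarrow0.
\end{equation}
The generic fibre of $\mathcal{M}$ is $M(g,h;\sigma,\tau)$. We define $\mathcal{M}'$ in the same way.

We first show that $\mathcal{M}$ and $\mathcal{M}'$ differ by a line bundle on $X$. Let $U$ be an isomorphism between the generic fibres, and let $V$ be its inverse. On a small affine open set, $\mathcal{M}$ and $\mathcal{M}'$ are the images of idempotent matrices $e$ and $e'$. There $U=e'Ue$ and $V=eVe'$ are matrices over $\Delta\otimes L$ with $VU=e$. Expanding their entries in a $k$-basis of $\Delta$, we get finitely many rational functions, which we call their coefficients.

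Let $Y\subset X$ be a prime divisor with local equation $\varpi$. Let $j_Y$ be the least order along $Y$ of a coefficient of $U$. Equivalently, $j_Y$ is the largest integer such that $\varpi^{-j_Y}U$ maps $\mathcal{M}$ to $\mathcal{M}'$ at the generic point of $Y$. So it does not depend on the choices, and it vanishes for almost all $Y$. Define $j'_Y$ in the same way for $V$.

The matrices $\varpi^{-j_Y}U$ and $\varpi^{-j'_Y}V$ have non-zero reductions over the noetherian domain $\Delta\otimes k(Y)$. By Lemma \ref{rank_one} so does their product $\varpi^{-j_Y-j'_Y}e$. Therefore $j_Y+j'_Y=0$. Put $G_0=\sum j_YY$. A rational function without poles along divisors is regular, so $U$ and $V$ extend to mutually inverse maps between $\mathcal{M}(G_0)$ and $\mathcal{M}'$.

Now we compare Euler characteristics. Write $\chi(G)$ for $\chi(X,O_X(G))$, and recall that
\begin{equation}\label{intersection}
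A\cdot B=\chi(G)-\chi(G-A)-\chi(G-B)+\chi(G-A-B)
\end{equation}
for any three divisors $A,B,G$. The cohomology groups of the sheaves in \eqref{sequence} are right vector spaces over $\Delta$, and $H^i(X,O_\Delta(G))=\Delta\otimes H^i(X,O_X(G))$. So the Euler characteristic of $\mathcal{M}(G)$ over $\Delta$ equals
\[
\chi(G-A)+\chi(G-B)-\chi(G)=\chi(G-A-B)-A\cdot B.
\]
The same formula holds for $\mathcal{M}'$. Put $G_1=G_0-A-B+A'+B'$. From $\mathcal{M}(G_0)\cong\mathcal{M}'$ we obtain
\[
\chi(G+G_1)-\chi(G)=A\cdot B-A'\cdot B'\qquad\text{for all }G.
\]
The right hand side does not depend on $G$, so \eqref{intersection} gives $G\cdot G_1=0$ for all $G$. The group $\Pic X$ is free and its intersection form is non-degenerate, because $X$ is an iterated blow-up of $\PP$. Hence $G_1$ is linearly equivalent to zero, and $A\cdot B=A'\cdot B'$.
\end{proof}

\section{Skew field associated to a bimodule}

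By a \textit{localization} of a ring $R$ we mean the ring obtained by universally inverting a set of square matrices over $R$. We use the following facts about free ideal rings (firs).
\begin{itemize}
\item The tensor ring of a bimodule over a skew field is a fir. So is a free product of skew fields over $k$. See \cite[\S2.6]{C06} and \cite[\S5.3]{C95}.
\item The localization of a fir $R$ at all full matrices is a skew field $\mathcal{U}(R)\supset R$, the universal skew field of fractions \cite[Corollary 7.5.14]{C06}. A matrix which becomes invertible under some homomorphism from $R$ to a skew field is full.
\item Every square matrix over a localization of $R$ is stably associated to the image of a square matrix over $R$, by Cramer's rule \cite[\S7.1]{C06}. So a localization of a localization is again a localization.
\end{itemize}
If $R'$ is a localization of $R$ and $W$ is an $R'$-bimodule, then every derivation $R\rightarrow W$ extends uniquely to $R'$. This is the universal property applied to the square-zero extension $R'\oplus W$.

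\begin{lemma}\label{recognition}
If a localization of a fir $R$ is a skew field, then it is $\mathcal{U}(R)$.
\end{lemma}
\begin{proof}
The inverted matrices are full, so the localization maps to $\mathcal{U}(R)$. The image is a skew subfield containing $R$, hence it is all of $\mathcal{U}(R)$.
\end{proof}

The ring $T_n$ is the tensor ring of the $F$-bimodule with generators $u,v$ and relation \eqref{relation}. So it is a fir, and $D_n=\mathcal{U}(T_n)$. Write $*$ for the free product over $k$, and from now on put
\[
\Delta=\mathcal{U}\big(F*k\langle z_1,z_2\rangle\big).
\]
By Lemma \ref{recognition} we have $\Delta=F\circ k(z_1)\circ k(z_2)$.

\begin{lemma}\label{stable}
There is an isomorphism $D_n\circ k(t)\cong\Delta$ which is the identity on $F$.
\end{lemma}
\begin{proof}
Formulas \eqref{substitution} define a homomorphism $F*k\langle z_1,z_2\rangle\rightarrow T_n*k[t]$. Since $c$ commutes with $x$, they give the identity
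\[
xz_1-z_1x+yz_2-z_2c^n=(xu-ux+yv-vc^n)+(xy-yx)t,
\]
which proves \eqref{inverse}. Conversely, define $t$ by \eqref{inverse} and then $u,v$ by \eqref{substitution}. The same identity shows that $u,v$ satisfy \eqref{relation}. So the homomorphism is an isomorphism. The skew field $D_n\circ k(t)$ is a localization of $D_n*k(t)$, hence of the fir $T_n*k[t]$, and Lemma \ref{recognition} applies.
\end{proof}

We use this isomorphism to view every $D_n$ as a skew subfield of $\Delta$ containing $F$.

We now define the invariant. For a skew field $D$ put $D^e=D\otimes D^{\op}$. A bimodule is the same as a left $D^e$-module, by the rule $(a\otimes b)w=awb$. The space $\Der(D,D^e)$ of derivations is a right $D^e$-module. It contains the derivation
\[
\iota(f)=f\otimes1-1\otimes f,
\]
and $\iota D^e$ is the submodule of inner derivations. We put
\[
H^1(D)=\Der(D,D^e)/\iota D^e.
\]
This right $D^e$-module is functorial for isomorphisms of skew fields.

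\begin{lemma}\label{ends}
Let $D=D_n$ and $S=D^e$. Then $\Der(D,S)=\iota S\oplus Q_n$. Here $\iota S$ is free with basis $\iota$, and $Q_n$ is isomorphic to the kernel of the row
\[
\rho_n=(x\otimes1-1\otimes x,\;\; y\otimes1-1\otimes c^n):S^2\rightarrow S.
\]
In particular $H^1(D_n)\cong Q_n$.
\end{lemma}
\begin{proof}
The ring $S$ is a free left module over $C=k(x,c)\otimes k(x,c)$, which is a localization of a polynomial ring in four variables. The elements $\iota(c),\iota(x)$ form a regular sequence in $C$. So left multiplication by $\iota(c)$ is injective on $S$, and left multiplication by $\iota(x)$ is injective on $S/\iota(c)S$.

Let $\delta:F\rightarrow S$ be a derivation. Applying it to $cf=fc$ we get
\[
\iota(c)\,\delta(f)=\iota(f)\,\delta(c)\qquad\text{for all }f\in F.
\]
For $f=x$ this shows that $\delta(c)=\iota(c)s$ for a unique $s\in S$. Since $\iota(c)$ commutes with $\iota(f)$, we can cancel it and obtain $\delta(f)=\iota(f)s$ for all $f\in F$.

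Thus every derivation $D\rightarrow S$ is, in a unique way, the sum of some $\iota s$ and a derivation vanishing on $F$. Derivations of $D$ are the same as derivations of $T_n$. Those vanishing on $F$ correspond to the columns $(\delta u,\delta v)$ which respect \eqref{relation}, that is, to the kernel of $\rho_n$.
\end{proof}

The next lemma shows that a free variable can be detected by $H^1$.

\begin{lemma}\label{free_variable}
If $D_n=E\circ k(t)$ for a skew field $E$, then $Q_n$ has a direct summand isomorphic to $D_n^e$.
\end{lemma}
\begin{proof}
Put $D=D_n$ and $S=D^e$. Note that $S$ is free both as a left and as a right $E^e$-module. Let $J_E$ be the kernel of the multiplication $E^e\rightarrow E$, and define $J_D\subset S$ similarly. The left ideal $J_E$ is generated by $\iota(E)$. It is maximal, because $E$ is a simple bimodule. Also $\Der(E,W)=\Hom_{E^e}(J_E,W)$ for every bimodule $W$.

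Since $D$ is a localization of $E*k[t]$, the map $\delta\mapsto(\delta|_E,\delta(t))$ is an isomorphism
\[
\Der(D,W)\cong\Der(E,W)\oplus W
\]
for every $D$-bimodule $W$. So $J_D\cong(S\otimes_{E^e}J_E)\oplus S$. The module $J_D$ is generated by the images of $x,y,c,u,v$ under $\iota$. By faithful flatness $J_E$ is also finitely generated, and therefore
\begin{equation}\label{induced}
\Der(E,S)=\Der(E,E^e)\otimes_{E^e}S.
\end{equation}

By Lemma \ref{ends} there is a right $S$-linear map $\lambda:\Der(D,S)\rightarrow S$ with $\lambda(\iota)=1$. Let $\lambda'$ be its restriction to the summand $\Der(E,S)$, and put $\iota_E=\iota|_E$. Then $1=\lambda'(\iota_E)+s\,\iota(t)$ for some $s\in S$, so $\lambda'(\iota_E)\notin J_D$. Restrict $\lambda'$ to $\Der(E,E^e)$ and expand its values in a basis of the right $E^e$-module $S$. Since $SJ_E\subset J_D$, one of the coordinates is a right $E^e$-linear map $\mu:\Der(E,E^e)\rightarrow E^e$ with $\mu(\iota_E)\notin J_E$.

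As $\mu$ runs over all right linear maps, the elements $\mu(\iota_E)$ form a left ideal of $E^e$. This ideal contains $J_E$, as we see by taking for $\mu$ the evaluations at elements of $E$. We have just shown that it is larger than $J_E$, so it contains $1$. Choose $\mu$ with $\mu(\iota_E)=1$, and extend it by \eqref{induced} to $\Der(E,S)\rightarrow S$. The right $S$-linear map
\[
\delta\mapsto\delta(t)-\iota(t)\,\mu(\delta|_E)
\]
vanishes on $\iota$. It takes the value $1$ on the derivation which kills $E$ and sends $t$ to $1\otimes1$. So it induces a surjection $H^1(D)\rightarrow S$, which splits.
\end{proof}

\section{Reduction to the rational surface}

A \textit{valuation} on a domain is a map $\nu$ from its non-zero elements to a totally ordered group, not necessarily abelian, such that $\nu(ab)=\nu(a)\nu(b)$ and $\nu(a+b)\ge\min(\nu(a),\nu(b))$. We put $\nu(0)=\infty$. For a skew field, the valuation ring is the set where $\nu\ge1$. The construction below is in the spirit of \cite{Lic}.

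\begin{lemma}\label{valuation}
The skew field $\Delta$ has a valuation $\nu$ whose valuation ring $\mathcal{V}$ contains $k$, $x$ and $c$, and which has the following properties.
\begin{enumerate}
\item The residue field is the field of rational functions $L=k(\xi,\eta)$, where $\xi,\eta$ are the residues of $x,c$.
\item Every inner automorphism of $\Delta$ preserves $\mathcal{V}$ and acts trivially on $L$.
\end{enumerate}
Moreover, $\Delta$ satisfies \eqref{regular}.
\end{lemma}
\begin{proof}
We first describe $\Delta$ by differential operators. Let $R$ be the algebra with generators $x,y,c,z_1,z_2$ and relations $cx=xc$, $cy=yc$. Take the set of variables
\[
Z=\{y_i,\ z_{l,i,j}\ :\ i,j\ge0,\ l=1,2\},
\]
and define two commuting derivations of $k\langle Z\rangle$ by
\[
\delta_1y_i=y_{i+1},\quad\delta_1z_{l,i,j}=z_{l,i+1,j},\qquad
\delta_2y_i=0,\quad\delta_2z_{l,i,j}=z_{l,i,j+1}.
\]
Then $R$ is the iterated Ore extension $k\langle Z\rangle[x;\delta_1][c;\delta_2]$, in which $xc=cx$. The identification is given by $y_i=\ad_x^i\,y$ and $z_{l,i,j}=\ad_x^i\ad_c^j\,z_l$, with inverse $y=y_0$, $z_l=z_{l,0,0}$.

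The derivations extend to commuting derivations of the free skew field $N=\mathcal{U}(k\langle Z\rangle)$. The noetherian domain
\[
\Lambda=N[x;\delta_1][c;\delta_2]
\]
is the localization of $R$ at the full matrices over $k\langle Z\rangle$. So its skew field of fractions $\Delta'$ is a localization of $R$.

Let $N_0=\mathcal{U}(k\langle y_0,y_1,\dots\rangle)$. It embeds in $N$, because $k\langle y_0,y_1,\dots\rangle$ is a retract of $k\langle Z\rangle$ and so full matrices stay full. The skew field of fractions of $N_0[x;\delta_1]$ is a localization of $k\langle x,y\rangle$, so it is $K$ by Lemma \ref{recognition}. Hence the skew field of fractions of $N_0[x;\delta_1][c]$ is $F$, and $F\subset\Delta'$. Now $F*k\langle z_1,z_2\rangle$ is a localization of $R$ at matrices which are invertible over $\Delta'$. Therefore $\Delta'$ is a localization of this fir, and $\Delta'=\Delta$ by Lemma \ref{recognition}.

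Next we define $\nu$ on $N$. By Lewin's theorem \cite{Lew}, $N$ embeds in the Malcev--Neumann series over the free group $\Phi$ on $Z$, taken with a two-sided invariant order. This gives a valuation $\nu_0:N^*\rightarrow\Phi$ with residue field $k$. Let $\varepsilon$ be a central variable, and define a homomorphism $\theta:k\langle Z\rangle\rightarrow N[\varepsilon]$ by
\[
\theta(y_i)=\varepsilon^iy_i,\qquad\theta(z_{l,i,j})=\varepsilon^{i+j}z_{l,i,j}.
\]
The image of a full matrix is invertible at $\varepsilon=1$, hence invertible over $N[[\varepsilon-1]]$. So it is not a zero divisor over $N[\varepsilon]$, and it is invertible over $N(\varepsilon)$. Thus $\theta$ extends to an embedding $N\rightarrow N((\varepsilon))$. Let $\delta_1,\delta_2$ act on series coefficientwise. Then $\theta\delta_i=\varepsilon\,\delta_i\theta$, because both sides are derivations along $\theta$ and they agree on $Z$.

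If $\theta(a)=a_r\varepsilon^r+a_{r+1}\varepsilon^{r+1}+\cdots$ with $a_r\ne0$, we put
\[
\nu(a)=(r,\nu_0(a_r))\in\mathbf{Z}\times\Phi,
\]
with the lexicographic order. This is a valuation on $N$ with residue field $k$, and
\begin{equation}\label{increase}
\nu(\delta_ia)>\nu(a)\qquad\text{for all }a\in N^*,\ i=1,2.
\end{equation}

For $f=\sum a_{ij}x^ic^j\in\Lambda$ put $\nu(f)=\min\nu(a_{ij})$. By \eqref{increase}, moving $x$ or $c$ past a coefficient only produces terms of larger value. It follows that $\nu(af)=\nu(a)\nu(f)$ and $\nu(fa)=\nu(f)\nu(a)$ for $a\in N^*$. It also follows that the elements with $\nu\ge1$ form a ring, whose quotient by the ideal $\nu>1$ is the polynomial ring $k[\xi,\eta]$. This quotient is a domain, so $\nu$ is a valuation on $\Lambda$.

We extend it to $\Delta$ by $\nu(f_1f_2^{-1})=\nu(f_1)\nu(f_2)^{-1}$; the axioms are checked by passing to common denominators. Multiplying $f_1$ and $f_2$ on the right by an element of $N^*$, we can always arrange $\nu(f_2)=1$. So the residue field is $k(\xi,\eta)$, which proves (1).

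Inner automorphisms preserve the condition $\nu\ge1$. Every element of $\Delta^*$ is the product of some $a\in N^*$ and a unit of $\mathcal{V}$. The unit acts trivially on $L$, since $L$ is commutative. We have $a^{-1}xa=x+a^{-1}\delta_1a$ and $a^{-1}ca=c+a^{-1}\delta_2a$, so $a$ fixes $\xi$ and $\eta$ by \eqref{increase}. This proves (2).

Finally let $L'\supset k$ be a commutative field, and let $f_1,f_2\in\Delta\otimes L'$ be non-zero. Expand them in a $k$-basis of $L'$. After multiplying $f_1$ on the left and $f_2$ on the right by elements of $\Delta^*$, we may assume that both lie in $\mathcal{V}\otimes L'$ and have non-zero images in $L\otimes L'$. The latter is a localization of $L'[\xi,\eta]$, hence a domain. So $f_1f_2\ne0$.
\end{proof}

We apply this valuation to the second factor of $\Delta^e$. Consider the subring $\mathcal{R}=\Delta\otimes\mathcal{V}^{\op}\subset\Delta^e$. We denote the reduction $\mathcal{R}\rightarrow\Delta\otimes L$ by a bar.

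\begin{lemma}\label{reduction}
Let $e,e'$ be idempotent $2\times2$ matrices over $\mathcal{R}$ such that the images of $\bar e$ and $\bar e'$ have rank one. Suppose that over $\Delta^e$ the image of $e$ is isomorphic to a direct summand of the image of $e'$. Then the images of $\bar e$ and $\bar e'$ are isomorphic.
\end{lemma}
\begin{proof}
There are matrices $U=e'Ue$ and $V=eVe'$ over $\Delta^e$ with $VU=e$. Given a non-zero matrix over $\Delta^e$, expand its entries in a $k$-basis of the first factor, and call the least value of $\nu$ on the coefficients the value of the matrix. A matrix has value $1$ exactly when it is defined over $\mathcal{R}$ and has non-zero reduction.

Choose non-zero $a,b\in1\otimes\Delta^{\op}$ such that $U_1=Ua$ and $V_1=bV$ have value $1$. We have
\[
U_1=e'U_1(a^{-1}ea),\qquad V_1=(beb^{-1})V_1e'.
\]
By Lemma \ref{valuation}(2), the matrices $a^{-1}ea$ and $beb^{-1}$ are defined over $\mathcal{R}$ and reduce to $\bar e$. So $\bar U_1=\bar e'\bar U_1\bar e$ and $\bar V_1=\bar e\bar V_1\bar e'$, and Lemma \ref{rank_one} gives $\bar V_1\bar U_1\ne0$.

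Thus $V_1U_1=(ba)(a^{-1}ea)$ has value $1$. The second factor has value $1$, hence so does $ba$. Therefore $\bar V_1\bar U_1=\gamma\bar e$ for some $\gamma\in L^*$, and the image of $\bar e$ is isomorphic to a direct summand of the image of $\bar e'$. The complement is a submodule of a free module and has rank zero, so it vanishes.
\end{proof}

It remains to put the three steps together. Part (1) of Theorem \ref{main_thm} is Lemma \ref{stable}, and the other two parts are the following statement.

\begin{theorem}
If $D_m\cong D_n$, then $m=n$. If $D_n\cong E\circ k(t)$ for a skew field $E$, then $n=0$.
\end{theorem}
\begin{proof}
Take $g,h,p,q\in\Delta$ with $gh\ne hg$ and $pq=qp$. Let $Q(g,h;p,q)$ be the kernel over $\Delta^e$ of the row
\begin{equation}\label{general_row}
(g\otimes1-1\otimes p,\;\; h\otimes1-1\otimes q).
\end{equation}
Put $(\sigma_0,\sigma_1)=(1,p)$ if $p\in\mathcal{V}$, and $(\sigma_0,\sigma_1)=(p^{-1},1)$ otherwise. Define $(\tau_0,\tau_1)$ from $q$ in the same way. These four elements generate a commutative subalgebra $C\subset\mathcal{V}^{\op}$. The rows \eqref{row} and \eqref{general_row} differ by an invertible diagonal matrix on the right. So by Lemma \ref{unimodular} the module $Q(g,h;p,q)$ is isomorphic to the image of an idempotent matrix over $\Delta\otimes C\subset\mathcal{R}$. The reduction of this matrix has image
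\[
M(g,h;\bar p,\bar q),
\]
where the residue of an element outside $\mathcal{V}$ is $\infty$.

The row $\rho_n$ has a right inverse over $F^e$, again by Lemma \ref{unimodular}. So its kernel commutes with extension of scalars, and
\[
Q_n\otimes_{D_n^e}\Delta^e\cong Q(x,y;x,c^n).
\]
The corresponding reduction is $M(x,y;\xi,\eta^n)$, and $\deg(\xi,\eta^n)=n$.

Let $\phi:D_m\rightarrow D_n$ be an isomorphism. By Lemma \ref{ends} and the functoriality of $H^1$, the module $Q_n$ is isomorphic to the kernel of the row $(\phi\otimes\phi)(\rho_m)$ over $D_n^e$. Extending scalars to $\Delta^e$ we get
\[
Q(x,y;x,c^n)\cong Q\big(\phi(x),\phi(y);\phi(x),\phi(c)^m\big).
\]
Let $\sigma$ and $\tau$ be the residues of $\phi(x)$ and $\phi(c)$. Lemma \ref{reduction} gives
\[
M(x,y;\xi,\eta^n)\cong M\big(\phi(x),\phi(y);\sigma,\tau^m\big),
\]
where $\tau^0$ is read as $1$. By Lemma \ref{chern},
\[
n=\deg(\sigma,\tau^m)=m\deg(\sigma,\tau).
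\]
So $n$ is a non-negative multiple of $m$. By symmetry $m$ is a non-negative multiple of $n$, hence $m=n$.

Now suppose that $D_n\cong E\circ k(t)$. By Lemma \ref{free_variable} the module $Q(x,y;x,c^n)$ has a direct summand isomorphic to $\Delta^e$. Lemma \ref{reduction}, applied with $e=\operatorname{diag}(1,0)$, shows that $M(x,y;\xi,\eta^n)$ is free of rank one. It is then isomorphic to $M(x,y;\infty,\infty)$, and Lemma \ref{chern} gives $n=\deg(\infty,\infty)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCSS} A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, P.~Swinnerton-Dyer, \textit{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. 121 (1985), 283--318.

\bibitem{BERRYZ} A.~Belov-Kanel, A.~Elishev, F.~Razavinia, L.~Rowen, J.-T.~Yu, W.~Zhang, \textit{Torus actions on free associative algebras, lifting and Bia{\l}ynicki-Birula type theorems}, arXiv:1901.01385.

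\bibitem{BR} A.~Berenstein, V.~Retakh, \textit{A short proof of Kontsevich's cluster conjecture}, C. R. Math. Acad. Sci. Paris 349 (2011), 119--122.

\bibitem{C95} P.~M.~Cohn, \textit{Skew fields: theory of general division rings}, Cambridge University Press, 1995.

\bibitem{C06} P.~M.~Cohn, \textit{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem{DV} H.~Derksen, J.~Vol\v{c}i\v{c}, \textit{Invariants of finite groups acting on (free) skew fields}, arXiv:2512.03223.

\bibitem{DY} V.~Drensky, J.-T.~Yu, \textit{Cancellation conjecture for free associative algebras}, arXiv:math/0606517.

\bibitem{Ho} M.~Hochster, \textit{Nonuniqueness of coefficient rings in a polynomial ring}, Proc. Amer. Math. Soc. 34 (1972), 81--82.

\bibitem{KPS} M.-A.~Knus, R.~Parimala, R.~Sridharan, \textit{Non-free projective modules over $\mathbb{H}[X,Y]$ and stable bundles over $\mathbb{P}_2(\mathbb{C})$}, Invent. Math. 65 (1981), 13--27.

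\bibitem{Kon} M.~Kontsevich, \textit{Noncommutative identities}, arXiv:1109.2469.

\bibitem{LS} K.~Lee, R.~Schiffler, \textit{Proof of a positivity conjecture of M.~Kontsevich on non-commutative cluster variables}, Compos. Math. 148 (2012), 1821--1832.

\bibitem{Lew} J.~Lewin, \textit{Fields of fractions for group algebras of free groups}, Trans. Amer. Math. Soc. 192 (1974), 339--346.

\bibitem{Lic} A.~I.~Lichtman, \textit{Valuation methods in division rings}, J. Algebra 177 (1995), 870--898.

\bibitem{OS} M.~Ojanguren, R.~Sridharan, \textit{Cancellation of Azumaya algebras}, J. Algebra 18 (1971), 501--505.

\bibitem{Sch} A.~H.~Schofield, \textit{Representations of rings over skew fields}, London Math. Soc. Lecture Note Series 92, Cambridge University Press, 1985.

\bibitem{Us07} A.~Usnich, \textit{The action of the Cremona group on the non-commutative ring}, arXiv:0710.4561.

\bibitem{Us10} A.~Usnich, \textit{Non-commutative Laurent phenomenon for two variables}, arXiv:1006.1211.

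\end{thebibliography}

\end{document}
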